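\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathcal R}

\begin{document}

\title[Cell-Like Equivalence of Boundaries]
{Cell-Like Equivalence of Boundaries for Coxeter and Right-Angled Artin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A word hyperbolic group determines its boundary up to equivariant homeomorphism, but a CAT(0) group need not. M. Bestvina asked whether all boundaries of a CAT(0) group are equivariantly cell-like equivalent. We show that the answer is yes for every finitely generated Coxeter group, and for every finitely generated right-angled Artin group and each of its finite index subgroups. If such a group acts geometrically on proper CAT(0) spaces $X$ and $Y$, then a single finite dimensional compactum admits equivariant cell-like maps onto both $\partial X$ and $\partial Y$. As a corollary, all boundaries of all groups commensurable with a given right-angled Artin group are cell-like equivalent.
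\end{abstract}

\maketitle

\section{Introduction}

Suppose a group acts geometrically on two proper CAT(0) spaces $X$ and $Y$. If the group is word hyperbolic, then $\partial X$ and $\partial Y$ are equivariantly homeomorphic. This fails for both right-angled Artin groups and Coxeter groups. C. Croke and B. Kleiner \cite{CK1} found a right-angled Artin group with non-homeomorphic boundaries, J. Wilson \cite{W} showed that it has uncountably many, and Y. Qing \cite{Q} found a Coxeter group with boundaries that are not equivariantly homeomorphic. The shape of the boundary is always an invariant (see \cite{B1} and \cite{O}). M. Bestvina asked whether $\partial X$ and $\partial Y$ must be cell-like equivalent (question 2.6 of \cite{B2}), and whether the equivalence can be taken to be equivariant (see \cite{GM1}).

Our goal is to answer the equivariant question for these two families. The main theorem (theorem \ref{main}) states that {\it if the group is a Coxeter group, or has finite index in a right-angled Artin group, then there is a finite dimensional compactum with equivariant cell-like maps onto both $\partial X$ and $\partial Y$.} The spaces need not be complexes, and a Coxeter group need not act as a reflection group.

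The closest earlier result is due to C. Guilbault and C. Mooney \cite{GM2}. They answered the equivariant question for the admissible groups of \cite{CK2}. These are certain graphs of groups with $\mathbb Z^2$ edge groups, and they include the example of \cite{CK1}. Mooney \cite{Mo} answered the non-equivariant question for direct products of infinite groups. Equivariant homeomorphisms are known for groups with isolated flats \cite{HK} and for some products (see \cite{BR} and \cite{Ru}). Our theorem requires no splitting and no restriction on flats.

The method comes from M. Mihalik and S. Tschantz \cite{MT}, who control a path by counting the walls that {\it bracket} a point of it, that is, the walls crossed both before and after the point. In proving their corollary 6.3 they observe that if a wall brackets a point of a CAT(0) geodesic, then by convexity its reflection nearly fixes that point. Proper discontinuity then bounds the number of such walls. In section 3 we use this argument to turn each side of each wall into a convex subset of $X$. For a Coxeter group we relate $\xi\in\partial X$ to $\eta\in\partial Y$ when no wall separates them. The bracket bound shows that the points related to $\xi$ form a nested intersection of contractible compacta.

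The Artin case takes more work. Conjugates of generators replace reflections, and the resulting walls cannot tell a direction in a standard flat from its opposite. In section 4 we describe a model boundary that depends only on the group. In section 5 the bracket bound shows that the ambiguous rays are tracked by standard flats, and that oppositely directed pairs can be removed from the relation without losing compactness.

Several ingredients have precedents. Convex separating sets built from minimal sets of central elements are used in \cite{CK2}. Visual boundary points are compared with orientations of walls in \cite{Gu}, \cite{FLM} and \cite{FFH}. Our Artin walls are indexed by the vertices of the extension graph of S. Kim and T. Koberda \cite{KK}, and similar coordinates appear in \cite{HuK}. The model boundary is the Roller boundary of a median space in the sense of E. Fioravanti \cite{F}. We make no claim about general CAT(0) groups, or about the conjecture in \cite{GM1} that the limit set of the diagonal action on $X\times Y$ can serve as the intermediate space.

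\section{Coxeter and Artin Preliminaries}

A {\it compactum} is a compact metrizable space. It is {\it cell-like} if it has the shape of a point. This property is invariant under homotopy equivalence. The inverse limit of a sequence of non-empty contractible compacta is cell-like, and in particular so is a nested intersection of such compacta (see \cite{MS}). A map of compacta is {\it cell-like} if each point preimage is cell-like (and so non-empty). {\it Cell-like equivalence} is the equivalence relation generated by such maps.

Our reference for CAT(0) spaces is \cite{BH}. An action is {\it geometric} if it is properly discontinuous, cocompact and isometric. If $X$ is a proper CAT(0) space, then $\bar X=X\cup\partial X$ is a compactum in the cone topology. For $K\subset X$ write $\bar K$ for the closure of $K$ in $\bar X$. If $K$ is closed and convex, then the ray from a point of $K$ to a point of $\bar K\cap \partial X$ lies in $K$, and $\bar K$ is contractible when non-empty. It follows that if a family of closed convex sets has a common point, then the closure of its intersection is the intersection of the closures.

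\begin{lemma}\label{nested}
Suppose $K_1,K_2,\ldots$ are closed convex subsets of a proper CAT(0) space $X$, any finitely many have a common point, and no point lies in all of them. Then $\bigcap_i \bar K_i$ is a cell-like subset of $\partial X$.
\end{lemma}

\begin{proof}
This set misses $X$, and it is the nested intersection of the contractible compacta $\overline{K_1\cap\cdots\cap K_n}$.
\end{proof}

Throughout, $G$ is an infinite group with finite generating set $S$. Either $(G,S)$ is a Coxeter system (the {\it Coxeter case}, see \cite{D}), or $G$ is a right-angled Artin group with standard generators $S$ (the {\it Artin case}, see \cite{Ch}). Let $\Lambda$ be the Cayley graph, with metric $d_\Lambda$, and let $\R$ be the set of conjugates of elements of $S$.

The {\it wall} of $r\in\R$ is the set of edges $(g,gs)$, $s\in S$, with $gsg^{-1}=r$. The end points of these edges form the set
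$$P_r=\{g\in G: g^{-1}rg\in S\}.$$
Note that $gP_r=P_{grg^{-1}}$ and that each vertex lies in exactly $|S|$ of the sets $P_r$.

Let $c_r(g)$ be the number of edges of the wall of $r$ on a path from $1$ to $g$. In the Coxeter case we count modulo 2, so that $c_r(g)\in\{0,1\}$ names the side of the wall containing $g$. In the Artin case we count with sign, so that $c_r(g)\in \mathbb Z$. This is well defined because opposite edges of a relator square lie in the same wall. In both cases
\begin{gather}
c_r(gh)=c_r(g)+c_{g^{-1}rg}(h),\label{cocycle}\\
d_\Lambda(g,h)=\sum_{r\in\R}|c_r(g)-c_r(h)|.\label{distance}
\end{gather}
The first equation is immediate, and the second is standard in the Coxeter case.

In the Artin case $\Lambda$ is the 1-skeleton of a CAT(0) cube complex $\Sigma$, the universal cover of the Salvetti complex. Extend each $c_r$ affinely over the cubes. For $s\in S$ let $lk(s)$ be the set of other generators commuting with $s$. The centralizer of any non-trivial power of $s$ is $\langle s\rangle\times\langle lk(s)\rangle$ (see \cite{Se}). Since distinct generators are independent in the abelianization, the map $r\mapsto r^m$ is injective on $\R$ for each $m\geq 1$, and $P_r=g(\langle s\rangle\times\langle lk(s)\rangle)$ for $r=gsg^{-1}$. Two edges of the wall of $r$ are dual to the same hyperplane iff they have the same $\langle s\rangle$-coordinate. So the hyperplanes of $\Sigma$ are the sets $c_r^{-1}(k+\frac12)$, $k\in\mathbb Z$, and equation (\ref{distance}) counts the hyperplanes separating $g$ from $h$.

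\section{Wall computations in a CAT(0) space}

In the Coxeter case let $H=G$ and $m=1$. In the Artin case let $H$ be a finite index subgroup of $G$, and choose $m\geq1$ so that $r^m\in H$ for all $r\in\R$. Suppose $H$ acts geometrically on a proper CAT(0) space $(X,d)$. Choose $x\in X$ and representatives $g_1=1,g_2,\ldots$ of the right cosets of $H$, and put $\phi(hg_i)=hx$ for $h\in H$. Then $\phi:G\to X$ is an $H$-equivariant quasi-isometry.

Choose $\mu$ so that $\phi$ is $\mu$-Lipschitz, and $\rho$ so that each point of $X$ is at distance less than $\rho$ from $\phi(G)$. Say $g\in G$ is {\it near} $p\in X$ if $d(\phi(g),p)<\rho$. Choose $L$ so that
\begin{equation}\label{step}
\hbox{if $g$ is near $p$, $h$ is near $q$ and $d(p,q)\leq1$, then } d_\Lambda(g,h)\leq L.
\end{equation}
Let $D=2(\rho+L\mu)+m\mu$, and for $r\in \R$ define
$$N_r=\{p\in X: d(p,r^mp)\leq D\}.$$
Displacement functions are convex, so $N_r$ is closed and convex. If $v\in P_r$, then $r^mv=vs^m$ for some $s\in S$, so $r^m$ moves $\phi(v)$ at most $m\mu$. Hence
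\begin{equation}\label{inN}
\hbox{if $g$ is near $p$ and $d_\Lambda(g,P_r)\leq L$, then } p\in N_r.
\end{equation}
In particular $\phi(P_r)\subset N_r$.

\begin{lemma}\label{bound}
There are constants $B$ and $E$ such that each point of $X$ lies in $N_r$ for at most $B$ elements $r\in\R$, and such that $d_\Lambda(g,P_r)\leq E$ whenever $g$ is near a point of $N_r$.
\end{lemma}

\begin{proof}
Suppose $g$ is near $p\in N_r$. Then $d(\phi(g),\phi(r^mg))\leq D+2\rho$, which bounds the length of $(g^{-1}rg)^m$. So $g^{-1}rg$ lies in a finite set $\R_0\subset\R$ that is independent of $p$, $g$ and $r$. Take $B=|\R_0|$ and $E=\max\{d_\Lambda(1,P_t):t\in\R_0\}$.
\end{proof}

\begin{lemma}\label{extend}
For each $r\in\R$ there is a unique locally constant function on $\bar X-\bar N_r$, also written $c_r$, such that $c_r(p)=c_r(g)$ whenever $p\in X-N_r$ and $g$ is near $p$.
\end{lemma}

\begin{proof}
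Suppose $p\in X-N_r$, $d(p,q)\leq 1$, $g$ is near $p$ and $h$ is near $q$. By (\ref{step}) and (\ref{inN}), a $\Lambda$-geodesic from $g$ to $h$ misses $P_r$, so $c_r(g)=c_r(h)$. Hence $c_r$ is well defined and locally constant on $X-N_r$.

Let $\xi\in\partial X-\bar N_r$ and let $\gamma$ be the ray to $\xi$ from a point $y\in N_r$. The convex function $d(\gamma(\cdot),N_r)$ vanishes at $0$ but not identically, so $d(\gamma(\tau),N_r)>1$ for some $\tau$. Let $U$ be the neighborhood of $\xi$ consisting of those $q\in\bar X$ such that the geodesic from $y$ to $q$ is longer than $\tau$ and at time $\tau$ lies in the open unit ball about $\gamma(\tau)$. This ball is connected and misses $N_r$. As $N_r$ is convex and contains $y$, each of these geodesics misses $N_r$ after time $\tau$. So $c_r$ is constant on $U\cap X$. Since $X$ is dense in $\bar X$, the lemma follows.
\end{proof}

We say $c_r(p)$ is {\it defined} when $p\in \bar X-\bar N_r$. For $h\in H$ we have $hN_r=N_{hrh^{-1}}$, and by (\ref{cocycle})
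\begin{equation}\label{equiv}
c_{hrh^{-1}}(hp)=c_{hrh^{-1}}(h)+c_r(p).
\end{equation}
For $k\in\{0,1\}$ in the Coxeter case, and $k\in[-\infty,\infty]$ in the Artin case, let
$$K_r(k)=N_r\cup\{p\in X-N_r: c_r(p)=k\}.$$
If $k$ is not an integer this is just $N_r$. Note that $\phi(g)\in K_r(k)$ if $c_r(g)=k$ or $g\in P_r$. By lemma \ref{extend}, $K_r(k)$ is closed, and its closure $\bar K_r(k)$ consists of the points of $\bar X$ at which $c_r$ is either undefined or equal to $k$.

\begin{proposition}\label{bracket}
For all $r$ and $k$:

i) the set $K_r(k)$ is convex,

ii) if a ray from a point of $K_r(k)$ to $\xi\in\partial X$ contains a point $p\notin K_r(k)$, then $c_r(\xi)$ is defined and equals $c_r(p)$, and

iii) if $p\in K_r(k)$, $h$ is near $p$ and $c_r(h)\neq k$, then $p\in N_r$.
\end{proposition}

\begin{proof}
By lemma \ref{extend}, a path from $K_r(k)$ to a point $p\notin K_r(k)$ meets $N_r$. If such a $p$ were on a geodesic with both ends in $K_r(k)$, the geodesic would meet $N_r$ on each side of $p$. Convexity would then give $p\in N_r$, which is false. This proves i). In ii) the ray meets $N_r$ before $p$, so by convexity the closed subray from $p$ to $\xi$ misses $\bar N_r$, and $c_r$ is constant on it. Part iii) is immediate from the definitions.
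\end{proof}

Parts i) and iii), with lemma \ref{bound}, are our form of the bracket bound of \cite{MT}. If $h$ is near a point of a geodesic, then at most $B$ walls have both ends of the geodesic on one side and $h$ on another. The Coxeter case of the main theorem needs nothing further, and a reader interested only in that case may go to theorem \ref{coxeter}.

\section{A model boundary}

In this section and the next we are in the Artin case. We use the following standard properties of CAT(0) cube complexes (see \cite{Sa} and \cite{F}), stated in terms of the coordinates $c_r$. A point of $\Sigma$ is determined by its coordinates, and each level set of each $c_r$ is convex. Finitely many pairwise intersecting convex subcomplexes have a common vertex. If $C$ is a convex subcomplex, the nearest point projection $\Sigma\to C$ replaces each coordinate $c_r(p)$ by the nearest point of the interval $c_r(C)$. In particular, for $g\in G$,
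\begin{equation}\label{gate}
d_\Lambda(g,C\cap G)=\sum_{r\in\R}\operatorname{dist}(c_r(g),c_r(C)).
\end{equation}

The coset $P_r$ spans a convex subcomplex $\Sigma_r$. It contains every cube that has an edge in the wall of $r$. A {\it clique} is a non-empty set $T\subset\R$ of pairwise commuting elements. Let $P_T=\bigcap_{t\in T}P_t$ and $\Sigma_T=\bigcap_{t\in T}\Sigma_t$. For a finite clique $T$ and $a\in\mathbb Z^T$ write $T^a=\prod_{t\in T}t^{a_t}$. We regard $\mathbb R^T$ as a coordinate subspace of $\mathbb R^{\R}$.

\begin{lemma}\label{walls}
i) If $T$ is a clique, then $T$ is conjugate into $S$ and $P_T\neq\emptyset$. The $T$-coordinates of a point of $\Sigma_T$ can be changed arbitrarily, with the other coordinates fixed, without leaving $\Sigma_T$. If $g\in P_T$ and $a\in\mathbb Z^T$, then $T^ag\in P_T$ and $c_r(T^ag)=c_r(g)+a_r$ for all $r$.

ii) If $r,t\in\R$ do not commute, then $c_r$ takes a single integer value $c_r(\Sigma_t)$ on $\Sigma_t$, and each $p\in\Sigma$ satisfies $c_r(p)=c_r(\Sigma_t)$ or $c_t(p)=c_t(\Sigma_r)$.

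iii) A point $p\in\Sigma$ lies in $\Sigma_t$ iff $c_r(p)=c_r(\Sigma_t)$ for all $r$ not commuting with $t$.
\end{lemma}

\begin{proof}
By (\ref{cocycle}), $c_r(rh)-c_r(h)$ is independent of $h$, and taking $h\in P_r$ shows that it equals $1$. If $r$ commutes with $t$, then $rP_t=P_t$, so $c_r$ is not constant on the connected complex $\Sigma_t$. Hence $\Sigma_t$ meets $\Sigma_r$. So each finite clique has a common vertex and has at most $|S|$ elements. Thus every clique $T$ is finite, and after translating we may assume $1\in P_T$ and $T\subset S$. Then $P_T=\langle T\rangle\times\langle\bigcap_{t\in T}lk(t)\rangle$, and $\Sigma_T$ is the corresponding product. Its first factor is $\mathbb R^T$, with coordinates $c_t$, and the other $c_r$ depend only on the second factor. This gives i).

Each edge of $\Sigma_t$ lies in the wall of an element commuting with $t$, which gives the first part of ii). For the second, follow a path from $p$ until it first meets $\Sigma_r\cup\Sigma_t$. Both $c_r$ and $c_t$ are constant on this (possibly trivial) path, and one of the two equations holds at its end.

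If $r$ commutes with $t$, then $c_r(\Sigma_t)=\mathbb R$ by i). So a point satisfying the equations in iii) is fixed by the projection to $\Sigma_t$. The converse is clear.
\end{proof}

Part ii) is the familiar Behrstock inequality in this setting.

Identify $p\in\Sigma$ with $(c_r(p))_{r\in\R}$, and let $M$ be the closure of $\Sigma$ in the compactum $[-\infty,\infty]^{\R}$. The action of $G$ extends to $M$ by $(gz)_r=c_r(g)+z_{g^{-1}rg}$. The {\it model boundary} is $\partial M=M-\Sigma$. The {\it support} of $z$ is $\{r:z_r\neq0\}$. Passing to limits in lemma \ref{walls} ii), for $z\in M$ and non-commuting $r,t\in\R$ we have
\begin{equation}\label{either}
z_r=c_r(\Sigma_t)\quad\hbox{or}\quad z_t=c_t(\Sigma_r).
\end{equation}
Let $M_t$ be the set of $z\in M$ with $z_r=c_r(\Sigma_t)$ for all $r$ not commuting with $t$. For a clique $T$ let $M_T=\bigcap_{t\in T}M_t$. By (\ref{either}), if $z_t\notin\mathbb Z$ then $z\in M_t$. A {\it slice} is a set of the form $\{z\in M: z_r=w_r\hbox{ for all }r\in\R'\}$, where $w\in M$ and $\R'\subset\R$.

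\begin{lemma}\label{model}
i) A point of $M$ lies in $\Sigma$ iff it has finite support and no infinite coordinate. The space $\partial M$ is a finite dimensional compactum.

ii) Every slice is cell-like.

iii) The $T$-coordinates of a point of $M_T$ can be changed arbitrarily in $[-\infty,\infty]$ without leaving $M_T$.

iv) If $z\in M$ and $\R'\subset\R$ is finite, there is $g\in G$ such that for each $r\in\R'$ we have $|c_r(g)-z_r|<1$ if $z_r$ is finite, and $g\in P_r$ if $z_r\notin\mathbb Z$. If $z$ has finite support, then one $g$ serves for all $r\in\R$.
\end{lemma}

\begin{proof}
Exhaust $\Sigma$ by finite convex subcomplexes $C_1\subset C_2\subset\cdots$ containing $1$. Let $\pi_k$ replace each coordinate $z_r$ by the nearest point of $c_r(C_k)$. This map is continuous and takes $\Sigma$, and therefore $M$, onto $C_k$. We have $\pi_k\pi_{k+1}=\pi_k$ and $\pi_k(z)\to z$. By compactness, the $\pi_k$ identify $M$ with the inverse limit of the $C_k$. In particular $\dim M\leq\dim\Sigma$.

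If $z$ has finite support and no infinite coordinate, then $z=\pi_k(z)\in\Sigma$ for large $k$. The converse is clear. A point of $\Sigma-C_k$ projects to the frontier of $C_k$ in $\Sigma$. By continuity, if $z\in M$ and $\pi_k(z)$ is interior to $C_k$, then $z=\pi_k(z)$. So $\Sigma=\bigcup_k\pi_k^{-1}(\operatorname{int}C_k)$ is open in $M$, proving i).

The slice given by $w$ and $\R'$ is the inverse limit of the sets
$$\{p\in C_k: c_r(p)=\pi_k(w)_r\hbox{ for all }r\in\R'\}.$$
These are non-empty, compact and convex, proving ii).

If $z\in M_T$ and $C_k$ meets $\Sigma_T$, then $\pi_k(z)\in\Sigma_T$ by lemma \ref{walls} iii). So $M_T$ is the closure of $\Sigma_T$, and iii) follows from lemma \ref{walls} i).

For iv), take $k$ so large that for each $r\in\R'$, $C_k$ meets $\Sigma_r$, and $z_r\in c_r(C_k)$ if $z_r$ is finite. Let $g$ be a vertex of the smallest cube containing $p=\pi_k(z)$. Then $|c_r(g)-c_r(p)|<1$ for all $r$. If $r\in\R'$ and $z_r\notin\mathbb Z$, then $z\in M_r$, so $p\in\Sigma_r$ and $g\in P_r$. If $z$ has finite support, take $\R'$ to be the support. For every other $r$ we have $c_r(p)=0=z_r$.
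\end{proof}

If $z$ has finite support, call a vertex $g$ as in the last sentence of iv) a {\it base vertex} for $z$. Note that $c_r(g)=z_r$ whenever $z_r$ is an integer.

\section{Tracking rays by flats}

Let $H$ and $X$ be as in section 3. Say $\xi\in\partial X$ {\it agrees with} $z\in M$ if $c_r(\xi)=z_r$ whenever $c_r(\xi)$ is defined. Equivalently, $\xi\in\bar K_r(z_r)$ for all $r$. For $g\in G$ let
$$K(g)=\bigcap_{r\in\R}K_r(c_r(g)).$$
This closed convex set contains $\phi(g)$, so $\xi\in\bar K(g)$ iff $\xi$ agrees with $g$.

Let $T$ be a clique. The Flat Torus theorem (II.7.1 of \cite{BH}), applied to the free abelian group $\langle t^m:t\in T\rangle$, gives an affine bijection $f$ from $\mathbb R^T$ to a flat in $X$ with $T^{ma}f(v)=f(v+ma)$ for $a\in\mathbb Z^T$. For fixed $g\in G$, the distance from $f(a)$ to $\phi(T^ag)$ is bounded over $a\in\mathbb Z^T$. For a unit vector $u\in\mathbb R^T$ let $e(u)\in\partial X$ be the end point of the ray $f([0,\infty)u)$. Then $e$ embeds the unit sphere of $\mathbb R^T$, and
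\begin{equation}\label{limit}
\hbox{if $|a_n|\to\infty$ and $a_n/|a_n|\to u$, then }\phi(T^{a_n}g)\to e(u).
\end{equation}
So $e(u)$ does not depend on $f$ or on the clique $T$ containing the support of $u$. Thus $e$ is defined on the set $V$ of unit vectors in $\mathbb R^{\R}$ whose support is a clique. By (\ref{limit}), $e$ is $H$-equivariant, where $H$ permutes the coordinates by conjugation.

\begin{lemma}\label{flat}
Suppose $u\in V$ has support $T$. Then $e(u)$ agrees with $z\in M$ iff $z\in M_T$. The map $e:V\to\partial X$ is injective.
\end{lemma}

\begin{proof}
Let $\xi=e(u)$ and let $a_n\in\mathbb Z^T$ be a lattice point nearest to $nu$. If $r$ commutes with every element of $T$, take $g\in P_{T\cup\{r\}}$. Then $\phi(T^{a_n}g)\in N_r$, so $\xi\in\bar N_r$.

Suppose instead that $r$ does not commute with some $t\in T$. Take $g\in P_T$ and let $g_n=T^{a_n}g\in P_t$. The points $\phi(g_n)$ stay a bounded distance from a ray to $\xi$. If $\xi\in\bar N_r$, they stay a bounded distance from $N_r$, and by lemma \ref{bound} the $g_n$ stay a bounded distance from $P_r$. This is impossible, since $c_t$ is constant on $P_r$ and $c_t(g_n)$ is unbounded. So $c_r(\xi)$ is defined, and $c_r(\xi)=c_r(g_n)=c_r(\Sigma_t)$ for large $n$. This proves the first assertion.

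We have also shown that $\xi\in\bar N_r$ iff $r$ commutes with every element of $T$. So if $e(u')=\xi$, the supports of $u$ and $u'$ lie in a common clique, and $u=u'$.
\end{proof}

\begin{proposition}\label{track}
Suppose $g\in G$, the points $p_n\in K(g)$ converge to $\xi\in\partial X$, and $h_n$ is near $p_n$. Then $\xi=e(u)$ for some $u\in V$, and $u_tc_t(h_n)\to+\infty$ for each $t$ in the support of $u$.
\end{proposition}

\begin{proof}
Let $h$ be near $p\in K(g)$. If $c_r(h)\neq c_r(g)$, then $p\in N_r$ by proposition \ref{bracket} iii). By lemma \ref{bound} there are at most $B$ such $r$, and each has $d_\Lambda(h,P_r)\leq E$. Let
$$T=\{r\in\R:|c_r(h)-c_r(g)|>E\}.$$
Then $\sum_{r\notin T}|c_r(h)-c_r(g)|\leq BE$. Assume $d_\Lambda(g,h)>BE$, so that $T\neq\emptyset$.

Suppose $r,t\in T$ do not commute. By lemma \ref{walls} ii) we may assume $c_r(g)=c_r(\Sigma_t)$. As $d_\Lambda(h,P_t)\leq E$, this gives $|c_r(h)-c_r(g)|\leq E$, a contradiction. So $T$ is a clique.

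For $t\in T$, compare formula (\ref{gate}) for $d_\Lambda(g,P_t)$ and for $d_\Lambda(h,P_t)$. The terms indexed by $T$ vanish in both, so $d_\Lambda(g,P_t)\leq E+BE$. Hence $T$ belongs to a finite list of cliques depending only on $g$. For each clique in the list fix $g_T\in P_T$. If $a_t=c_t(h)-c_t(g)$ for $t\in T$, then (\ref{distance}) and lemma \ref{walls} i) give
$$d_\Lambda(h,T^ag_T)\leq d_\Lambda(g,g_T)+BE.$$

Apply this to the $h_n$. Every subsequence has a further subsequence on which $T$ is constant, $|a_n|\to\infty$, and $a_n/|a_n|$ converges to some $u$. By (\ref{limit}), $\xi=e(u)$. Along this subsequence $u_tc_t(h_n)\to+\infty$ whenever $u_t\neq0$. By lemma \ref{flat}, $u$ does not depend on the subsequence, and the result follows.
\end{proof}

For $z\in M$ let $\R(z)=\{t\in\R:z\in M_t\}$, and let $V(z)$ be the set of $u\in V$ with support in $\R(z)$. For $g\in G$ we have $\R(g)=\{t:g\in P_t\}=gSg^{-1}$.

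\begin{corollary}\label{finite}
Suppose $z\in M$ has finite support and $g$ is a base vertex for $z$. Then $V(z)$ is compact, and $e$ maps it homeomorphically onto the set of points of $\partial X$ that agree with $z$. This set lies in $\bar K(g)$.
\end{corollary}

\begin{proof}
The vertex $g$ shares all integer coordinates of $z$. Hence $\R(z)\subset\R(g)$, so that $V(z)$ is a finite union of spheres. For the same reason, a point that agrees with $z$ agrees with $g$. Such a point lies in $\bar K(g)$, and so in $e(V)$ by proposition \ref{track}. Now apply lemma \ref{flat}.
\end{proof}

Let $A\subset\partial X\times\partial M$ be the set of pairs $(\xi,z)$ such that $\xi$ agrees with $z$. By lemma \ref{extend}, $A$ is closed. Call $(\xi,z)\in A$ {\it opposed} if $z$ has finite support (so that $\xi=e(u)$ for a unique $u\in V$) and, for every $t$ with $z_t$ infinite, $u_t$ is non-zero with sign opposite to that of $z_t$. Define
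$$Z_X=\{(\xi,z)\in A:(\xi,z)\hbox{ is not opposed}\}.$$
By (\ref{equiv}) and the equivariance of $e$, this set is $H$-invariant.

For example, if $G=\mathbb Z^2$ then $\partial M$ is the boundary of a square and $A$ is the whole torus $\partial X\times\partial M$. The fiber of $Z_X$ over a corner of the square is a union of three closed quadrants of the circle $\partial X$. Over any other point of $\partial M$ it is a closed semicircle.

\begin{proposition}\label{closed}
The set $Z_X$ is compact.
\end{proposition}

\begin{proof}
Suppose the pairs $(\xi_n,z^n)\in A$ converge to an opposed pair $(\xi,z)$, with $\xi=e(u)$. We must show that $(\xi_n,z^n)$ is opposed for large $n$. Let $T$ be the set of $t$ with $z_t$ infinite, which is non-empty since $z\notin\Sigma$. For $t\in T$ let $\epsilon_t=\pm1$ be the sign of $z_t$, so that $\epsilon_tu_t<0$. Let $g$ be a base vertex for $z$. Then $T$ is a clique, $g\in P_T$ and $\xi\in\bar K(g)$. Since $\R(g)$ is finite, after discarding finitely many $n$ we have:

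\smallskip
a) $\epsilon_t(z^n_t-c_t(g))>0$ for $t\in T$, and

b) $|z^n_r-c_r(g)|<1$ for $r\in\R(g)-T$.

\begin{claim}\label{CL1}
If $r\notin\R(g)$ commutes with every element of $T$, then $z^n_r=c_r(g)$.
\end{claim}

\begin{proof}
The first edge of a geodesic from $g$ to its projection on $\Sigma_r$ lies in the wall of some $q\in\R(g)$ with $c_q(g)\notin c_q(\Sigma_r)$. By lemma \ref{walls} i), $q$ does not commute with $r$. So $q\notin T$, and $c_q(\Sigma_r)$ is an integer other than $c_q(g)$. By b) it is not $z^n_q$ either. By (\ref{either}), both $z^n_r$ and $c_r(g)$ equal $c_r(\Sigma_q)$.
\end{proof}

Let $\gamma$ and $\gamma_n$ be the rays from $\phi(g)$ to $\xi$ and $\xi_n$. Then $\gamma$ lies in $K(g)$. Define a 1-Lipschitz function on $G$ by
$$b(h)=\max_{t\in T}\ \epsilon_t(c_t(h)-c_t(g)).$$

\begin{claim}\label{CL2}
If $p$ is a point of $\gamma_n$, $h$ is near $p$ and $b(h)<0$, then $p\in K(g)$.
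\end{claim}

\begin{proof}
By a), $c_t(h)\neq z^n_t$ for every $t\in T$. Suppose $p\notin K_r(c_r(g))$ for some $r$. By proposition \ref{bracket} ii),
$$z^n_r=c_r(\xi_n)=c_r(p)=c_r(h)\neq c_r(g).$$
So $r\notin T$, and $z^n_r$ is an integer other than $c_r(g)$. By b) and claim \ref{CL1}, $r$ fails to commute with some $t\in T$. Since $g\in P_t$, we have $c_r(g)=c_r(\Sigma_t)$. Now (\ref{either}), applied to $h$ and to $z^n$, gives $c_t(h)=c_t(\Sigma_r)=z^n_t$, a contradiction.
\end{proof}

By proposition \ref{track}, $\xi$ has a neighborhood $U$ in $\bar X$ such that $b(h)<-L$ whenever $h$ is near a point of $U\cap K(g)$. By the definition of the cone topology, there is an integer $j_0$ such that $\gamma([j_0,\infty))\subset U$ and, for all large $n$, $\gamma_n([j_0,\infty))\subset U$ and $d(\gamma_n(j_0),\gamma(j_0))\leq1$. Fix such an $n$, and for each integer $j\geq j_0$ choose $h_j$ near $\gamma_n(j)$.

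Since $\gamma(j_0)\in U\cap K(g)$, (\ref{step}) gives $b(h_{j_0})<0$. If $b(h_j)<0$, then $\gamma_n(j)\in U\cap K(g)$ by claim \ref{CL2}. So $b(h_j)<-L$, and (\ref{step}) gives $b(h_{j+1})<0$. By induction $\gamma_n(j)\in K(g)$ for all $j\geq j_0$, and $\xi_n\in\bar K(g)$.

Corollary \ref{finite}, applied to the point $g\in M$, now shows that $\xi_n=e(u^n)$ with $u^n\to u$. For large $n$ we have $\epsilon_tu^n_t<0$ for all $t\in T$, and so $z^n\in M_T$ by lemma \ref{flat}. Hence $z^n_r=c_r(g)$ whenever $r$ fails to commute with some element of $T$. With claim \ref{CL1}, this gives $z^n_r=c_r(g)$ for all $r\notin\R(g)$, so $z^n$ has finite support. By b) and a), if $z^n_t$ is infinite then $t\in T$ and $z^n_t$ has sign $\epsilon_t$. Thus $(\xi_n,z^n)$ is opposed.
\end{proof}

\section{Proof of Main Theorem}

We treat the two cases separately and then combine them. When two spaces are present, a superscript or subscript indicates the space to which a construction of section 3 is applied.

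\begin{theorem}\label{coxeter}
Suppose $(G,S)$ is a finitely generated Coxeter system and $G$ acts geometrically on the proper CAT(0) spaces $X$ and $Y$. Let
$$Z=\{(\xi,\eta)\in\partial X\times\partial Y: c_r(\xi)=c_r(\eta)\hbox{ whenever both are defined}\}.$$
Then $Z$ is compact and $G$-invariant, and its projections to $\partial X$ and $\partial Y$ are cell-like.
\end{theorem}

\begin{proof}
The set $Z$ is closed by lemma \ref{extend} and invariant by (\ref{equiv}). By symmetry it suffices to consider the fiber over a point $\xi\in\partial X$. Let $\R_\xi$ be the set of $r$ for which $c_r(\xi)$ is defined. The fiber is
$$\partial Y\cap\bigcap_{r\in\R_\xi}\bar K^Y_r(c_r(\xi)).$$
We verify the hypotheses of lemma \ref{nested} for the convex sets $K^Y_r(c_r(\xi))$.

Given finitely many $r\in\R_\xi$, take $g\in G$ with $\phi_X(g)$ so close to $\xi$ in $\bar X$ that $c_r(g)=c_r(\xi)$ for each of them. Then $\phi_Y(g)$ lies in each of the corresponding sets.

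Suppose $q\in Y$ lies in all of the sets, and let $g$ be near $q$. Let $\R_1$ be the set of $r$ with $q\in N^Y_r$, so that $|\R_1|\leq B_Y$. For $r\in\R_\xi-\R_1$ we have $c_r(g)=c_r(\xi)$. So $\xi\in\bar K^X_r(c_r(g))$ for every $r\in\R-\R_1$. By proposition \ref{bracket} i), the ray $\gamma$ from $\phi_X(g)$ to $\xi$ lies in $K^X_r(c_r(g))$ for each such $r$. Let $h$ be near any point of $\gamma$. By proposition \ref{bracket} iii) and lemma \ref{bound}, $c_r(h)\neq c_r(g)$ for at most $B_X$ elements $r\notin\R_1$. Then (\ref{distance}) gives $d_\Lambda(g,h)\leq B_X+B_Y$. This is impossible, since $\gamma$ is unbounded.
\end{proof}

\begin{theorem}\label{artin}
Suppose $G$ is a finitely generated right-angled Artin group with model boundary $\partial M$, and a finite index subgroup $H$ of $G$ acts geometrically on the proper CAT(0) space $X$. Then the projections of $Z_X$ to $\partial X$ and $\partial M$ are $H$-equivariant cell-like maps.
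\end{theorem}

\begin{proof}
We know that $Z_X$ is compact and invariant. There are four kinds of fiber.

\medskip
\noindent{\bf Case 1.} The fiber over $\xi\in\partial X-e(V)$.

\noindent Choose $g_n\in G$ with $\phi(g_n)\to\xi$. Then $\xi$ agrees with any accumulation point of the $g_n$ in $M$. So the points of $M$ with which $\xi$ agrees form a slice. By corollary \ref{finite}, no point of this slice has finite support. Hence the slice lies in $\partial M$ and equals the fiber. It is cell-like by lemma \ref{model} ii).

\medskip
\noindent{\bf Case 2.} The fiber over $\xi=e(u)$.

\noindent Let $T$ be the support of $u$, and for $t\in T$ let $w_t=\pm\infty$ have the sign of $u_t$. By lemmas \ref{flat} and \ref{model} i), the fiber consists of those $z\in M_T$ satisfying at least one of the following: $z$ has infinite support; $z_r$ is infinite for some $r\notin T$; $z_t=w_t$ for some $t\in T$.

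Identify $[-\infty,\infty]$ with $[0,1]$, and move $z_t$ linearly to $w_t$ for all $t\in T$ at once. This homotopy stays in $M_T$ by lemma \ref{model} iii), and it preserves each of the three conditions. So the fiber deformation retracts to the slice $\{z\in M_T:z_t=w_t\hbox{ for all }t\in T\}$, and is cell-like.

\medskip
\noindent{\bf Case 3.} The fiber over a point $z\in\partial M$ with infinite support.

\noindent No pair $(\xi,z)$ is opposed, so the fiber is $\partial X\cap\bigcap_r\bar K_r(z_r)$. By lemma \ref{model} iv), any finitely many of the sets $K_r(z_r)$ contain a common point $\phi(g)$. Suppose $p$ lies in all of them and $h$ is near $p$. By proposition \ref{bracket} iii) and lemma \ref{bound}, $z_r=c_r(h)$ with at most $B$ exceptions. Then $z$ has finite support, contrary to assumption. So lemma \ref{nested} applies.

\medskip
\noindent{\bf Case 4.} The fiber over a point $z\in\partial M$ with finite support.

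\noindent Let $T\neq\emptyset$ be the set of $t$ with $z_t$ infinite, and let $\epsilon\in\{\pm1\}^T$ be the vector of signs of these coordinates. Then $T\subset\R(z)$. Each $r\in\R(z)$ commutes with each $t\in T$, since otherwise $z_t=c_t(\Sigma_r)$ would be finite. By corollary \ref{finite} the fiber is homeomorphic to
$$F=\{u\in V(z):\epsilon_tu_t\geq0\hbox{ for some }t\in T\}.$$
For $u\in F$ and $0<\tau\leq1$ let $v=(1-\tau)u+\tau\epsilon$. Then $\epsilon_tv_t>0$ for some $t\in T$, and the support of $v$ is a clique in $\R(z)$. So $v/|v|\in F$, and this homotopy contracts $F$ to $\epsilon/|\epsilon|$.
\end{proof}

To obtain a single intermediate space we use a result of E. Swenson \cite{Sw} and one of R. Sher \cite{Sh}.

\begin{theorem}\label{swenson}
(Swenson) If a group acts geometrically on a proper CAT(0) space $X$, then $\partial X$ is finite dimensional.
\end{theorem}

\begin{theorem}\label{sher}
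(Sher) If there is a cell-like map between two finite dimensional compacta, then they have the same shape.
\end{theorem}

Applying theorem \ref{sher} over each fiber of the second map shows that a composition of two cell-like maps between finite dimensional compacta is cell-like.

\begin{theorem}\label{main}{\bf (Main theorem)}
Suppose $H$ is a finitely generated Coxeter group, or a finite index subgroup of a finitely generated right-angled Artin group. If $H$ acts geometrically on the proper CAT(0) spaces $X$ and $Y$, then there are a finite dimensional compactum $Z$ with an action of $H$, and $H$-equivariant cell-like maps
$$\partial X\longleftarrow Z\longrightarrow\partial Y.$$
\end{theorem}

\begin{proof}
If $H$ is finite, both boundaries are empty. Otherwise the Coxeter case follows from theorems \ref{coxeter} and \ref{swenson}. In the Artin case let
$$Z=\{(\xi,z,\eta)\in\partial X\times\partial M\times\partial Y:(\xi,z)\in Z_X\hbox{ and }(\eta,z)\in Z_Y\}.$$
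This set is compact and invariant. The spaces $Z$, $Z_X$ and $Z_Y$ are finite dimensional by theorem \ref{swenson} and lemma \ref{model} i). Each fiber of $Z\to Z_X$ is a copy of a fiber of $Z_Y\to\partial M$. By theorem \ref{artin}, both maps in $Z\to Z_X\to\partial X$ are cell-like, and hence so is their composition. The same argument applies to $Z\to\partial Y$.
\end{proof}

\section{Consequences of the Main Theorem}

The model boundary depends on neither $H$ nor $X$, so we may compare boundaries of different groups. Recall that two groups are {\it commensurable} if they have isomorphic finite index subgroups.

\begin{corollary}
Suppose $\Gamma_1$ and $\Gamma_2$ are commensurable with the same finitely generated right-angled Artin group, and $\Gamma_i$ acts geometrically on the proper CAT(0) space $X_i$. Then $\partial X_1$ and $\partial X_2$ are cell-like equivalent through finite dimensional compacta.
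\end{corollary}

\begin{proof}
For each $i$, some finite index subgroup of the Artin group acts geometrically on $X_i$. By theorem \ref{artin}, both boundaries are equivalent to $\partial M$.
\end{proof}

The next result is a cell-like version of A. Dranishnikov's rigidity conjecture \cite{Dr}, which asks for a homeomorphism.

\begin{corollary}
Suppose $(W,S)$ and $(W,S')$ are finitely generated Coxeter systems for the same group $W$. Then the boundaries of their Davis complexes are the images of a single compactum under $W$-equivariant cell-like maps.
\end{corollary}

\begin{proof}
By G. Moussong's theorem (see chapter 12 of \cite{D}), both Davis complexes are proper CAT(0) spaces on which $W$ acts geometrically.
\end{proof}

A sequence of group elements may converge in $\bar X$ and have many accumulation points in $\bar Y$. Guilbault and Mooney \cite{GM2} raise the question of whether it can spread out only in directions of flatness, as detected by the Tits metric. For Coxeter groups we obtain the following bound.

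\begin{corollary}
Suppose a finitely generated Coxeter group $W$ acts geometrically on the proper CAT(0) spaces $X$ and $Y$, with base points $x$ and $y$. For each $\xi\in\partial X$ there is $\eta_0\in\partial Y$ such that whenever $g_n\in W$, $g_nx\to\xi$ and $g_ny\to\eta$, the Tits distance from $\eta$ to $\eta_0$ is at most $\pi/2$.
\end{corollary}

\begin{proof}
If $c_r(\xi)$ and $c_r(\eta)$ are both defined, they equal $c_r(g_n)$ for large $n$. So $\eta$ lies in the fiber over $\xi$ in theorem \ref{coxeter}. That fiber is $\bigcap_i\bar K_i$, where the $K_i$ are nested non-empty closed convex subsets of $Y$ with empty intersection.

The rest is a standard argument (compare \cite{CL}). Let $y_i$ be the projection of $y$ to $K_i$, and let $\eta_0\in\partial Y$ be an accumulation point of the $y_i$. A Busemann function $\beta$ for $\eta$ can be computed, up to a constant, from a ray in $K_i$. Projection to $K_i$ does not increase distances, so $\beta(y_i)\leq\beta(y)$. By convexity $\beta\leq\beta(y)$ on each segment $[y,y_i]$, and so on the ray from $y$ to $\eta_0$. The asymptotic slope of $\beta$ on this ray is $-\cos\angle(\eta,\eta_0)$. Hence $\angle(\eta,\eta_0)\leq\pi/2$, and this angle is the Tits distance.
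\end{proof}

\end{document}
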